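\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\R{\mathbf{R}}
\def\C{\mathbf{C}}
\def\Z{\mathbf{Z}}
\def\F{\mathcal{F}}
\def\Rea{\mathrm{Re}\,}
\def\Ima{\mathrm{Im}\,}
\newcommand{\sect}[1]{\par\vspace{.2in}\noindent{\bf #1}\par\nopagebreak\vspace{.1in}}
\newcommand{\stat}[2]{\par\vspace{.1in}\noindent{\bf #1.} {\em #2}\par\vspace{.1in}}
\title{Slit circular triangles, Gol'dberg's constant and the Belgian chocolate problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We study holomorphic functions in the unit disk whose zeros and $1$-points
lie close to the origin. A one-parameter family of circular triangles with a
slit provides extremal functions. We use this family to find the exact range
of the parameter in Blondel's Belgian chocolate problem, in terms of a
harmonic measure, and to prove the conjecture of Bergweiler and Eremenko
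on the value of Gol'dberg's constant $A_2$.
\end{abstract}

\sect{0. Introduction}

Consider a function $f$, holomorphic in the unit disk $U$, with $N_0$ zeros
and $N_1$ $1$-points, counting multiplicity, where
\begin{equation}\label{N}
0<N_0,N_1<\infty,\qquad N_0\neq N_1.
\end{equation}
We call the zeros and $1$-points {\em special}, and denote by $r(f)$ the
largest absolute value of a special point. In 1973 Gol'dberg \cite{G} showed
that $A_2=\inf r(f)$ is positive, and asked for its value.

Bergweiler and Eremenko \cite{BE} proposed an extremal function.
The quotient of the upper half-plane $H$ by the group
$$G_0=\langle \tau\mapsto\tau/(1-2\tau),\ \tau\mapsto\tau+4\rangle$$
is conformally equivalent to $U\backslash\{\pm\mu\}$, where
$\mu\approx0.0252896$. The modular function descends to a function $f_0$ in
$U$ whose special points are a simple zero at $-\mu$ and a double $1$-point
at $\mu$. They proved that $0.00587<A_2\leq\mu$, and that $f_0$ is extremal
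among functions with only two distinct special points; see also \cite{HS}.
They conjectured that $A_2=\mu$.

A related question comes from control theory. A polynomial is {\em stable} if
all its roots have negative real parts. A number $\delta>0$ is
{\em admissible} if there are stable real polynomials $x,y$ with
$\deg x\geq\deg y$ for which
\begin{equation}\label{choc}
(s^2-2\delta s+1)\,x(s)+(s^2-1)\,y(s)
\end{equation}
is stable. Blondel \cite{B} offered a kilogram of Belgian chocolate for
deciding the case $\delta=0.9$, and another for finding all admissible
$\delta$. The first question was answered in \cite{PDV}. For the second one,
see \cite{BHLO,E}. The admissible numbers form an interval $(0,\delta^*)$,
and the best bounds known to us are
$$0.9808348\leq\delta^*\leq0.999579,$$
due to Charles and Boston \cite{CB} and to Bergweiler and Eremenko \cite{BE},
respectively.

In this paper we solve both problems. To describe $\delta^*$, remove from $H$
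the half-disk $|\tau+1/2|\leq1/2$, the segment $[0,ih]$, and their translates
by even integers. There is exactly one $h$ for which the segments and the
semicircles have equal harmonic measures at $i\infty$. Let $\omega^*$ be the
harmonic measure of the rest of the boundary for this $h$.
Our results (Theorems 1 and 2) are
$$\delta^*=\cos\frac{\pi\omega^*}{2}\qquad\mbox{and}\qquad A_2=\mu.$$
We know no expression for $\omega^*$ in classical functions. Elementary
estimates of it give $0.9836<\delta^*<0.99$. The only numerical
information on $\mu$ that we take from \cite{BE} is $\mu<0.026$.

The method comes from the work of Eremenko and Gabrielov \cite{EG} on real
solutions of Painlev\'e VI. They represent a real isomonodromic deformation
by a circular polygon with a growing slit. The circles fix the monodromy,
the tip of the slit is a critical point of the developing map, and conformal
invariants depend monotonically on the length of the slit. We construct such
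a family with monodromy in the modular group, and prove by an index count that
none of its members can be improved. This count is modeled on the proof by
Rouch\'e's theorem that finite Blaschke products are extremal in Pick's
problem; related index formulas appear in \cite{CDF}. The use of traces in
$\Gamma(2)$ to limit the possible monodromy is taken from \cite{BE}.

\sect{1. Developing maps}

Let $\Omega=\C\backslash\{0,1\}$, and let
$\Lambda(\tau)=1-\lambda(\tau)=1-16e^{\pi i\tau}+\ldots$, where $\lambda$ is
the classical modular function. Then $\Lambda:H\to\Omega$ is the universal
covering, with group $\Gamma(2)$. It maps the ideal triangle with vertices
$-1,0,\infty$ onto $H$, and these vertices go to $\infty,0,1$.

We call the multi-valued function $T=\Lambda^{-1}\circ f$ the
{\em developing map} of $f$. Along an arc ending at a special point $p$, a
branch of $T$ tends to a {\em cusp} $v_1/v_2\in\mathbf{Q}\cup\{\infty\}$.
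We represent the cusp by a primitive integer vector $v=(v_1,v_2)$.
Modulo $2$, this vector is $(0,1)$ at a zero and $(1,0)$ at a $1$-point.
If $p$ is simple, the monodromy around $p$ is
\begin{equation}\label{P}
P_v(u)=u+2\det(v,u)\,v.
\end{equation}
After the cusp is moved to $\infty$ by $SL(2,\Z)$, we have
\begin{equation}\label{log}
T(z)=\frac{1}{\pi i}\log(z-p)+\mbox{a function holomorphic at }p.
\end{equation}
A simple arc joining two special points determines two cusps $v,v'$. The
number $d=|\det(v,v')|$ depends only on the isotopy class of the arc.

The {\em distance} $\rho$ in a simply connected region will always be the
conformally invariant one, equal to $|z-z'|/|1-\overline{z}z'|$ in $U$.

\stat{Lemma 1}{Let a simply connected region $G\subset U$ contain exactly two
special points, both simple, at distance $\rho$ in $G$. Let $d$ correspond
to a simple arc joining them in $G$. If $\rho<0.13$ then $d\leq1$, and if
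$\rho<0.5$ then $d\leq2$.}

{\em Proof.} Suppose that $d\geq1$. By a conformal change of the variable we
may assume that $G=U$ and the points are $\mp s$, where $\rho=2s/(1+s^2)$.
Fix a branch of $T$ on $(-s,s)$, with cusps $v$ at $-s$ and $v'$ at $s$. The
positive harmonic function $u_v(\tau)=\Ima\tau/|v_2\tau-v_1|^2$ is invariant
under $P_v$. Moving $v$ to $(1,0)$ we see that $u_vu_{v'}\leq d^{-2}$.

The function $\pi u_v\circ T$ is single-valued in $U\backslash[s,1)$. By
(\ref{log}) it majorizes the Green function of this region with pole at $-s$.
The region is mapped onto the right half-plane by
\begin{equation}\label{W}
W_s(z)=\frac{\sqrt{(1-z/s)(1-sz)}}{1+z},\qquad W_s(0)=1.
\end{equation}
Therefore
$$\pi u_v(T(0))\geq\log\frac{W+1}{W-1},\qquad\mbox{where}\quad
W^2=W_s(-s)^2=1+\frac{1+\rho}{1-\rho}.$$
The same holds for $v'$. So $W\geq\coth(\pi/2d)$, that is,
$(1-\rho)/(1+\rho)\leq\sinh^2(\pi/2d)$. This gives $\rho>0.139$ for $d\geq2$,
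and $\rho>0.53$ for $d\geq3$, which proves the lemma.

\sect{2. Functions with one zero and two $1$-points}

Let $\F$ be the class of functions with $N_0=1$, $N_1=2$ and $f(0)=0$.
Denote the $1$-points by $\zeta_1,\zeta_2$. Join a base point to
$0,\zeta_1,\zeta_2$ by simple arcs with no other common points, and let
$a,b_1,b_2$ be the cusps of one branch of $T$ along these arcs. If
$\zeta_1=\zeta_2$ we use one arc, so that $b_1=b_2$. Put
$$d_1=\det(a,b_1),\qquad d_2=\det(a,b_2),\qquad d_0=\det(b_1,b_2).$$
Then $d_1,d_2$ are odd and $d_0$ is even. For any $f$ satisfying (\ref{N}),
we denote by $t(f)$ the absolute value of the trace of the monodromy along a
circle surrounding all special points.

\stat{Lemma 2}{If $f\in\F$ and $r(f)\leq0.091$, then $t(f)=6$, and for one
choice of the sign
\begin{equation}\label{markov}
d_1^2+d_2^2+d_0^2\pm2d_0d_1d_2=2.
\end{equation}
If moreover $d_0=0$, then some branch of $T$ has cusps $a=0$ and
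$b_1=b_2=\infty$.}

{\em Proof.} The monodromy along the circle is a product of
$P_a,P_{b_1},P_{b_2}$ in some order. By (\ref{P}) its trace is $2-4N$, where
$N$ is the left-hand side of (\ref{markov}). The parities of the $d_j$ give
$N\equiv2\pmod 8$. So either $N=2$ and $t(f)=6$, or $t(f)\geq26$.
In the second case, inequality (\ref{km}) of Appendix I gives $m<3.04$ for
the modulus $m$ defined there. But (\ref{star}) with $n=2$ gives $m>3.08$.

If $d_0=0$, then $b_1=\pm b_2$ and $|d_1|=1$. So the matrix with columns
$b_1,\pm a$ belongs to $\Gamma(2)$, and we apply its inverse to $T$.
This proves the lemma.
\vspace{.1in}

Now let the $1$-points be $\zeta\in H$ and $\overline{\zeta}$. Take a small
positive base point, and straight segments as the arcs. We call $f$
{\em standard} if $a=0$ and $b_1=b_2=\infty$ for some branch of $T$. By
(\ref{P}), standard functions with the same $\zeta$ have the same monodromy.

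\stat{Lemma 3}{If $f\in\F$ has $1$-points $\zeta\in H$ and $\overline{\zeta}$,
and $|\zeta|\leq0.091$, then $f(z)$ or $f(-z)$ is standard.}

{\em Proof.} We may assume that $\zeta=re^{i\phi}$ with $0<\phi\leq\pi/2$.

Let $\phi\leq0.2$. The function $\sqrt z/(1-z)$ maps $G=U\backslash(-1,0]$
onto the right half-plane. It sends the $1$-points to conjugate points with
arguments $\pm\theta$, where $\theta\leq\phi/2+r\phi/(1-r)<0.13$. Their
distance is $\sin\theta$. As $d_0$ is even, Lemma 1 gives $d_0=0$, and $f$ is
standard by Lemma 2.

Let $\phi>0.2$, and let $G$ be the disk cut along the radius from
$\overline\zeta$ to $\partial U$. The distance between $0$ and $\zeta$ in $G$
is $\rho=|W-1|/|W+1|$, where by (\ref{W})
$$W=W_r(re^{2i\phi})=\sqrt{2\sin\phi}\;e^{i(\phi/2-\pi/4)}\,
\frac{\sqrt{1-r^2e^{2i\phi}}}{1+re^{2i\phi}}.$$
The logarithm of the last fraction has absolute value less than $0.1$. So
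$|\arg W|\leq\pi/4$ and $0.57<|W|<1/0.57$. It follows that
$2\Rea W>0.6(1+|W|^2)$, which means that $\rho<0.5$. By Lemma 1,
$|d_1|=1$, and in the same way $|d_2|=1$. Now (\ref{markov}) gives
$d_0\in\{0,\pm2\}$.

Move the base point to the negative axis along a small upper semicircle.
This preserves $a$ and $b_1$, and replaces $b_2$ by $P_a^{\pm1}b_2$. So $d_0$
is replaced by $d_0'=d_0\pm2$. Since also $d_0'\in\{0,\pm2\}$, one of
$d_0,d_0'$ is zero. Accordingly, $f(z)$ or $f(-z)$ is standard.
This proves the lemma.

\sect{3. Slit triangles and their evolution}

The function $e^{\pi i\tau}$ identifies $(H/2\Z)\cup\{i\infty\}$ with a disk.
For $h>0$, let $Q_h$ be the simply connected region obtained by removing from
it the half-disk $|\tau+1/2|\leq1/2$ and the segment $[0,ih]$. Its boundary
consists, in the positive order, of
\begin{itemize}
\item[] the semicircle $C$ from $-1$ to $0$,
\item[] the slit $S$, whose left bank is traced up and right bank down,
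\item[] the interval $I=[0,1]$.
\end{itemize}
The angle between $C$ and $S$ is zero, and both angles at the ends of $I$ are
right angles. We call $Q_h$ a {\em slit triangle}.

Let $T_h$ map $U^+=U\cap H$ conformally onto $Q_h$ so that $[-1,0]$, $[0,1]$
and the upper semicircle correspond to $C$, $S$ and $I$. Put
$$\zeta(h)=T_h^{-1}(i\infty),\qquad q(h)=T_h^{-1}(ih)\in(0,1),\qquad
F_h=\Lambda\circ T_h.$$

\stat{Proposition 1}{The function $F_h$ extends to a real standard function
of the class $\F$, with $1$-points $\zeta(h)$ and $\overline{\zeta(h)}$.
Its only critical point is $q(h)$, and it is simple. Near each point of
$\partial U$, every branch of its developing map extends conformally across
$\partial U$ and maps $\partial U$ into $\R\cup\{\infty\}$.}

{\em Proof.} As $\Lambda$ is a holomorphic function of $e^{\pi i\tau}$, the
function $F_h$ is holomorphic and locally univalent in $U^+$. Its only special
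point there is $\zeta(h)$. Since $\Lambda$ maps $C$ into $(-\infty,0)$ and $S$
into $(0,1)$, we can extend $F_h$ to $U$ by reflection. The corner between
$C$ and $S$ is a corner of the triangle $(-1,0,\infty)$, so $0$ is a simple
zero. The angle is doubled at $q(h)$, and preserved at all other points
of $(-1,1)$. Reflection in $(0,q(h))$ corresponds to
$\tau\mapsto-\overline\tau$, so $F_h$ is standard.

The last statement follows by reflection in $I$. At $z=\pm1$, a right angle
is mapped onto a right angle bounded by circular arcs, and two reflections
give a conformal extension. This proves the proposition.
\vspace{.1in}

So, as in \cite{EG}, changing the length of the slit is an isomonodromic
deformation. Let $\omega_C,\omega_S,\omega_I$ be the harmonic measures of the
sides of $Q_h$ at $i\infty$. Computing them in $U^+$ at $\zeta=\zeta(h)$,
we find
\begin{equation}\label{omega}
\pi\omega_I=2\arg\frac{1+\zeta}{1-\zeta},\qquad
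\pi(1-\omega_S)=\arg\frac{\zeta}{(1-\zeta)^2}.
\end{equation}

\stat{Lemma 4}{The argument of $\zeta(h)$ takes all values in $(0,\pi)$.
There is exactly one $h^*$ for which $\omega_S=\omega_C$. If
$\omega^*=\omega_I(h^*)$, then
$$\zeta(h^*)=i\gamma^*,\qquad\gamma^*=\tan(\pi\omega^*/4).$$}

{\em Proof.} The three harmonic measures, and hence $\zeta(h)$, depend
continuously on $h$. By the maximum principle, $\omega_C$ and $\omega_I$
strictly decrease as the slit lengthens. By Beurling's estimate,
$\omega_S\to0$ as $h\to0$, and $\omega_S\to1$ as $h\to\infty$. So $h^*$ exists
and is unique.

By (\ref{omega}), $\arg\zeta\leq\pi(1-\omega_S)\to0$ as $h\to\infty$.
As $h\to0$, both $\omega_C$ and $\omega_I$ stay away from zero, so $\zeta$
tends to the common endpoint $-1$ of the corresponding sides of $U^+$.
Thus $\arg\zeta\to\pi$.

Finally, the difference of the harmonic measures of $[0,1]$ and $[-1,0]$ in
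$U^+$ is odd under $z\mapsto-\overline z$, and positive for $\Rea z>0$. So
$\zeta(h^*)$ is pure imaginary, and (\ref{omega}) gives its value.
This proves the lemma.
\vspace{.1in}

In Appendix II we show that
\begin{equation}\label{num}
0.091<\omega^*<0.11545,\qquad\mbox{and hence}\qquad\gamma^*<0.091.
\end{equation}

\sect{4. The extremal property of slit triangles}

\stat{Proposition 2}{No standard function with $1$-points
$\zeta(h),\overline{\zeta(h)}$ is meromorphic in a neighborhood of
$\overline U$.}

{\em Proof.} Suppose that $f$ is such a function. Let $T$ and $T_1$ be
developing maps of $F_h$ and $f$ with the same monodromy. We always continue
them along the same path. Put
$$V=\frac{T_1-T}{T'}\cdot\frac{T-\overline T}{T_1-\overline T}.$$
This expression does not change when one element of $SL(2,\R)$ is applied to
both $T$ and $T_1$. So $V$ is single-valued. It is the pull-back by $T$ of a
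vector pointing along the hyperbolic geodesic from $T(z)$ to $T_1(z)$.
We compute its winding number near $\partial U$ in two ways.

Let $z_0\in\partial U$. We may assume that $T(z_0)$ is finite. By
Proposition 1, near $z_0$ we have $\overline{T(z)}=T(1/\overline z)$ and
$\Ima T=O(1-|z|)$. If $f(z_0)\in\Omega$, then $\Ima T_1$ is bounded away from
zero near $z_0$. Otherwise $T_1$ is the image under an element of $SL(2,\Z)$
of $(n/\pi i)\log(z-z_0)+O(1)$, with $n\geq1$. In both cases
$\Ima T_1\geq c/|\log(1-|z|)|$ with some $c>0$. Therefore $T_1\not\equiv T$,
and $(T_1-T)/(T_1-\overline T)\to1$ as $|z|\to1$. By compactness of
$\partial U$,
$$V(z)=(1+o(1))(z-1/\overline z)\quad\mbox{uniformly as}\quad|z|\to1.$$
So the winding number is $1$.

On the other hand, the second factor in the definition of $V$ has positive
real part. So the index of $V$ at a point equals the order of $(T_1-T)/T'$
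at this point. At each of the three special points, $T$ and $T_1$ have the
same cusp. If we move it to $\infty$, then by (\ref{log}) the difference
$T_1-T$ is holomorphic while $T'$ has a pole. So the index is at least $1$.
At $q(h)$ the index is at least $-1$, and at all other points it is
non-negative. Thus the winding number is at least $3-1=2$. This contradiction
proves the proposition.

\sect{5. The Belgian chocolate problem}

\stat{Theorem 1}{A number $\delta>0$ is admissible if and only if
$$\delta<\delta^*=\cos(\pi\omega^*/2),$$
where $\omega^*$ is defined in Lemma 4. We have $0.9836<\delta^*<0.99$.}

{\em Proof.} Put $z=(s-1)/(s+1)$ and $\gamma^2=(1-\delta)/(1+\delta)$. Then
$\Rea s>0$ corresponds to $z\in U$, and
\begin{equation}\label{subst}
z=\frac{s^2-1}{(s+1)^2},\qquad
z^2+\gamma^2=(1+\gamma^2)\frac{s^2-2\delta s+1}{(s+1)^2}.
\end{equation}
For $\delta<1$ we take $\gamma>0$. Then $\delta<\delta^*$ means that
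$\gamma>\gamma^*$.

Suppose that $\delta$ is admissible. Then $\delta\neq1$, since otherwise
(\ref{choc}) vanishes at $s=1$. Let $f(z)$ be the ratio of $(s^2-1)y(s)$ to
the polynomial (\ref{choc}). This is a real rational function of the class
$\F$, whose $1$-points are the roots of $z^2+\gamma^2$. If $\delta>1$, these
roots are real and lie on both sides of $0$. This is impossible, because $0$
is the only point of $(-1,1)$ where $f$ vanishes, and $f$ changes sign there.
So $\delta<1$. If $\gamma\leq\gamma^*$, then by (\ref{num}) and Lemma 3 one of
the rational functions $f(\pm\gamma z/\gamma^*)$ is standard. Its $1$-points
are $\pm i\gamma^*$, which contradicts Proposition 2 with $h=h^*$.
Thus $\delta<\delta^*$.

Conversely, let $\gamma^*<\gamma<1$. The real function
$f(z)=F_{h^*}(\gamma^*z/\gamma)$ is holomorphic on $\overline U$. Write
$f=zg_0$ and $1-f=(z^2+\gamma^2)g_1$. Then $g_0,g_1$ have no zeros in
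$\overline U$, and
$$g_1=\gamma^{-2}+zg,\qquad g_0=-\gamma^{-2}z-(z^2+\gamma^2)g,$$
where $g$ is real and holomorphic on $\overline U$. Replace $g$ in these
formulas by a Taylor polynomial of high degree. We obtain real polynomials
$p_0,p_1$ without zeros in $\overline U$, such that
$zp_0+(z^2+\gamma^2)p_1=1$. For $n\geq\max\deg p_j$, the functions
$$x(s)=(1+\gamma^2)(s+1)^np_1(z),\qquad y(s)=(s+1)^np_0(z)$$
are stable real polynomials of degree exactly $n$. By (\ref{subst}), the
polynomial (\ref{choc}) equals $(s+1)^{n+2}$. So $\delta$ is admissible.

The numerical bounds follow from (\ref{num}). This completes the proof.
\vspace{.1in}

{\em Remark.} For $\delta^*\leq\delta<1$ the proof uses neither the
reality of $x,y$ nor the condition on their degrees. So in this range there
are no solutions even with complex coefficients.

\sect{6. Moving a critical value}

For Gol'dberg's problem we need a version of the slit variation that applies
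to functions without symmetry. This is Schiffer's interior variation.

\stat{Lemma 5}{Let $f\in\F$ have distinct $1$-points $\zeta_1,\zeta_2$ and a
critical point $q$. Then for small $\epsilon\in\C$ there are functions in
$\F$ whose $1$-points satisfy
\begin{equation}\label{var}
\log|\zeta_j(\epsilon)|=\log|\zeta_j|+
\Rea\frac{\epsilon\,(1-|\zeta_j|^2)}{q(q-\zeta_j)(1-q\overline{\zeta_j})}
+o(\epsilon).
\end{equation}}

{\em Proof.} All special points are simple, so $q$ is not special. Take a
closed disk $B\subset U$ about $q$ containing no special points and no other
critical points. Let $\chi$ be a smooth function supported in $B$ and equal
to $1$ near $q$. For small $\epsilon$, the map $g=f+\epsilon\chi f'/(z-q)$ is
quasiregular and has the same special points as $f$. Its Beltrami coefficient
is $\epsilon\chi_{\overline z}/(z-q)+O(\epsilon^2)$. Let $\psi$ be the
quasiconformal self-map of $U$ with the same coefficient which fixes $0$ and
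$1$. Then $g\circ\psi^{-1}\in\F$, and its $1$-points are $\psi(\zeta_j)$.

By differentiable dependence on parameters \cite[Ch. V]{A},
$\psi(z)=z+v(z)+o(\epsilon)$. Here
$v_{\overline z}=\epsilon\chi_{\overline z}/(z-q)$, $v(0)=0$, and $v/z$ is pure
imaginary on $\partial U$. Thus $v+\epsilon(1-\chi)/(z-q)$ is holomorphic in
$U$. These conditions imply that outside $B$
$$\frac{v(z)}{z}=-\frac{\epsilon}{q(z-q)}
+\frac{\overline\epsilon z}{\overline q(1-\overline qz)}+ic,\qquad c\in\R.$$
Taking the real part at $\zeta_j$ we obtain (\ref{var}).

\stat{Lemma 6}{For every $h$ there is $f\in\F$ with $r(f)<|\zeta(h)|$.}

{\em Proof.} Apply Lemma 5 to $F_h$, with $q=q(h)$ and real $\epsilon$. The
coefficient of $\epsilon$ in (\ref{var}) is the same for $\zeta=\zeta(h)$ and
for $\overline\zeta$, so it is enough to show that it is not zero.

If it is zero, then $(\zeta-q)/(1-q\zeta)$ is pure imaginary. Then $[-1,q]$
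and $[q,1]$ have equal harmonic measures at $\zeta$ in $U^+$, and these
measures are less than $1/2$. So the union of $I$ and the right bank of the
slit has harmonic measure greater than $1/2$ in $Q_h$. But in the larger
region where only the slit is removed, its harmonic measure is exactly $1/2$,
by the symmetry $\tau\mapsto-\overline\tau$. This contradiction proves the
lemma.

\sect{7. Gol'dberg's problem}

Let $\mu_1=2\mu/(1+\mu^2)<0.052$ be the distance between $-\mu$ and $\mu$.
We have $f_0=\Lambda\circ\Pi^{-1}$, where $\Pi:H\to U\backslash\{\pm\mu\}$ is
the covering with group $G_0$.

\stat{Proposition 3}{The minimum of $r(f)$ over $\F$ is $\mu_1$. Every
extremal function is a composition of $f_0$ with an automorphism of $U$.}

{\em Proof.} The infimum is at most $\mu_1$, as $f_0$ shows. A minimizing
sequence is normal in the ring $0.06<|z|<1$ by Montel's theorem. The images of
the circle $|z|=1/2$ wind once around $0$ and twice around $1$, so no limit is
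constant, finite or infinite. By the maximum principle a subsequence converges
in $U$, and by Hurwitz's theorem its limit is extremal.

Let $f$ be any extremal function, with $|\zeta_2|\leq|\zeta_1|\leq\mu_1$.
By Lemma 2, $t(f)=6$. There are three cases.

{\em Case 1. $|\zeta_2|<|\zeta_1|$.} Inequality (\ref{star}) with $n=2$ gives
$m>3.64$, so $f$ has a critical point by Lemma A3. Lemma 5 permits us to
decrease $|\zeta_1|$ while keeping $|\zeta_2|<|\zeta_1|$. This contradicts
extremality.

{\em Case 2. $|\zeta_1|=|\zeta_2|$ and $\zeta_1\neq\zeta_2$.} By Lemma 3, after
a rotation $f$ is standard, with $1$-points $\zeta$ and $\overline\zeta$.
By Lemma 4 there is $h$ with $\arg\zeta(h)=\arg\zeta$. If
$|\zeta|<|\zeta(h)|$, then $f(z\zeta/\zeta(h))$ contradicts Proposition 2.
So $r(f)\geq|\zeta(h)|$, and by Lemma 6, $f$ is not extremal.

{\em Case 3. $\zeta_1=\zeta_2$.} By Lemma 2, some branch $T$ has monodromy
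group $G_0$. So $\psi=\Pi\circ T$ is single-valued, and extends to a
holomorphic self-map of $U$ with $f=f_0\circ\psi$. We have $\psi(0)=-\mu$ and
$\psi(\zeta_1)=\mu$. Since $|\zeta_1|\leq\mu_1$, the Schwarz lemma shows that
$|\zeta_1|=\mu_1$ and that $\psi$ is an automorphism.
This proves the proposition.

\stat{Theorem 2}{Every holomorphic function in $U$ satisfying (\ref{N}) has
$r(f)\geq\mu$. Equality holds only for $f_0(e^{i\theta}z)$ and
$1-f_0(e^{i\theta}z)$. Thus $A_2=\mu$.}

{\em Proof.} Suppose that $r(f)\leq\mu<0.026$. We use the notation of
Appendix I. We have $m\geq\log(1/r(f))>3.649$. For $t\geq18$, inequality
(\ref{km}) gives $m<3.42$. So $t\in\{6,10,14\}$.

If $t=14$, there are at most $7$ special points by Lemma A1. Then
(\ref{star}) gives $m>3.84$, while (\ref{km}) gives $m<3.75$.

If $t=10$, then by Lemma A1 there are at most $5$ special points, and
$b\leq2$. Then (\ref{star}) gives $m>3.92$, while Lemma A2 gives $m<3.83$.

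So $t=6$, and $\{N_0,N_1\}=\{1,2\}$ by Lemma A1. Replacing $f$ by $1-f$ if
necessary, we assume that $N_0=1$. Two points of the disk $|z|\leq\mu$ are at
distance at most $\mu_1$, with equality only for opposite points of its
boundary. Move the zero of $f$ to the origin by an automorphism, and apply
Proposition 3. We conclude that $f=f_0\circ\psi$, where the automorphism $\psi$
sends two opposite points of the circle $|z|=\mu$ to $\pm\mu$. So $\psi$ is a
rotation. This completes the proof.

\sect{Appendix I. Rings and closed geodesics}

Let $f$ satisfy (\ref{N}), with $r(f)\leq r\leq0.1$. Let $K$ be the union of
the segments joining $0$ to the special points. The ring $U\backslash K$ is
conformally equivalent to the cylinder
$$\{w:|\Rea w|<m/2\}/2\pi i\Z,$$
where $\Rea w$ increases towards $\partial U$. We call $m$ its modulus.

Suppose that $K$ consists of at most $n$ segments, where $n\geq2$. By Dubinin's
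dissymmetrization theorem \cite[\S4.4]{D}, the modulus is smallest for $n$
equally spaced segments of length $r$. In that case it equals $M(r^n)/n$, where
$M(s)$ is the modulus of Gr\"otzsch's ring $U\backslash[0,s]$. Since
$M(s)>\log\left((1+\sqrt{1-s^2})^2/s\right)$, see \cite[Ch. II]{LV}, we obtain
\begin{equation}\label{star}
m>\log\frac1r+\frac{\log4}{n}-10^{-4}.
\end{equation}

The image of a circle surrounding $K$ has winding numbers $N_0$ and $N_1$ about
$0$ and $1$. By (\ref{N}) it is not homotopic to a multiple of a loop around a
puncture. So it is homotopic to a closed hyperbolic geodesic
$\Gamma\subset\Omega$. The length of $\Gamma$ is $2\pi k$, where
$t=t(f)=2\cosh\pi k$. As for all elements of $\Gamma(2)$, $t\equiv2\pmod4$.

Realize the universal cover of $\Omega$ as the strip $|\Rea\Theta|<\pi/2$,
with the metric $|d\Theta|/\cos\Rea\Theta$, so that the imaginary axis covers
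$\Gamma$. Then $f$ lifts to a holomorphic function
$\Theta(w)=\vartheta+i\varphi$ with
$$|\vartheta|<\pi/2,\qquad\Theta(w+2\pi i)=\Theta(w)+2\pi ik.$$
The mean of $\vartheta$ over the circle $\Rea w=s$ is $ks+\mathrm{const}$.
This gives the well-known inequality
\begin{equation}\label{km}
m\leq\pi/k=\pi^2/\cosh^{-1}(t/2).
\end{equation}

\stat{Lemma A1}{If $t\leq14$, then $N_0+N_1\leq7$. If $t\leq10$, then there
are positive integers $a,b$ such that $t=4ab+2$ and $\{N_0,N_1\}=\{a+b,b\}$,
and the tangent vector of $\Gamma$ makes $a+b$ counterclockwise turns in the
plane.}

{\em Proof.} The real line cuts $\Omega$ into two ideal triangles. So it cuts
$\Gamma$ into an even number of simple arcs, each cutting off one vertex of a
triangle. Write $L$ or $R$ according to whether this vertex lies to the left or
to the right of the arc. The resulting cyclic word contains both letters. With
$$L=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
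R=\begin{pmatrix}1&0\\1&1\end{pmatrix},$$
it is conjugate to the monodromy along $\Gamma$, see \cite{S}. Hence it
belongs to $\Gamma(2)$ and has trace $t$.

A word $L^iR^j$ belongs to $\Gamma(2)$ only if $i=2a$ and $j=2b$, and then
$t=4ab+2$. A word $L^iR^jL^{i'}R^{j'}$ has trace $2+(i+i')(j+j')+iji'j'$.
When the length is even, this trace is an even number not exceeding $14$ only
for the cyclic words $(L^2R)^2$ and $(LR^2)^2$, where it equals $14$. Words
with more blocks have traces at least $18$. So for $t\leq14$ the length is at
most $8$. The curve $\Gamma$ crosses $(-\infty,0)$, $(0,1)$ and $(1,\infty)$
at least $N_0$, $|N_0-N_1|$ and $N_1$ times, respectively. Thus
$\max N_j\leq4$, and $N_0+N_1\leq7$.

For $t\leq10$ the word is $L^{2a}R^{2b}$. So $\Gamma$ goes $a$ times around one
puncture, keeping it on the left, and then $b$ times around another, keeping it
on the right. The second puncture is $\infty$, since otherwise the winding
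number about it would be negative. Hence $\{N_0,N_1\}=\{a+b,b\}$. Each of the
$2(a+b)$ arcs is isotopic in its half-plane to a counterclockwise semicircle,
which gives the last statement. This proves the lemma.

\stat{Lemma A2}{If $t\leq10$, and $b$ is as in Lemma A1, then
$$m\leq\frac1k\left(\frac\pi2+\arctan\frac bk\right).$$}

{\em Proof.} Let $\sigma$ be the density of the hyperbolic metric of $\Omega$.
For a closed curve in $\Omega$, let $\mathcal{A}$ be the integral of its
winding number against the hyperbolic area. In the sense of distributions,
$\Delta\log\sigma=\sigma^2-2\pi\delta_0-2\pi\delta_1$. Along a geodesic, the
derivative of $\log\sigma$ in the direction of the right normal is minus the
Euclidean curvature. So Green's formula and Lemma A1 give
$$\mathcal{A}(\Gamma)=2\pi(N_0+N_1)-2\pi(a+b)=2\pi b.$$
Put
$$\alpha(s)=\frac1{2\pi}\int_{\Rea w=s}\tan\vartheta\,d\varphi.$$
The area form on the strip is $d(\tan\vartheta\,d\varphi)$. By Stokes'
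theorem, the $f$-image of the circle $\Rea w=s$ has
$\mathcal{A}=2\pi(b+\alpha(s))$. As $f$ is holomorphic in $U$, all winding
numbers of this image are non-negative. So $\alpha\geq-b$. Integrating over the
same circle and using the Cauchy--Schwarz inequality, we obtain
$$\alpha'(s)=\frac1{2\pi}\int\frac{|\Theta'|^2}{\cos^2\vartheta}|dw|
\geq\left|\frac1{2\pi}\int(1+i\tan\vartheta)\,d\varphi\right|^2
=k^2+\alpha^2.$$
Therefore $m\leq\int_{-b}^\infty(k^2+\alpha^2)^{-1}d\alpha$, which proves the
lemma.

\stat{Lemma A3}{If $t=6$ and $m\geq3.64$, then $f$ has a critical point.}

{\em Proof.} Here $k=0.5610\ldots$. Let $\vartheta_\pm$ be the boundary values
of $\vartheta$ on $\Rea w=\pm m/2$. The function
$g=\pi-\vartheta_++\vartheta_-$ is non-negative and has mean $\pi-km$. So its
Fourier coefficients satisfy $|g_n|\leq\pi-km<1.1$. Solving the Dirichlet
problem, we find that for real $\theta$
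$$\Rea\Theta'(i\theta)=k-\frac12\sum_{n\neq0}
\frac{ng_ne^{in\theta}}{\sinh(nm/2)}
\geq k-1.1\sum_{n=1}^\infty\frac{n}{\sinh(1.82n)}>0,$$
because the last sum is less than $0.48$. So the linear homotopy from
$\Theta(i\theta)$ to $ik\theta$ consists of immersions. It projects to a
regular homotopy from the $f$-image of the circle $\Rea w=0$ to $\Gamma$. By
Lemma A1, the tangent vector of this image makes two turns. By the argument
principle, $f'$ has a zero inside the corresponding Jordan curve in $U$.
This proves the lemma.

\sect{Appendix II. Estimates of $\omega^*$}

We prove (\ref{num}). It is convenient to reflect $Q_h$ in the imaginary axis.
Then $I=[-1,0]$, and $C$ consists of the points $\tau=\xi+i\eta$ with
$\eta^2=\xi(1-\xi)\leq1/4$. On $C$, the product formula for the sine becomes
\begin{equation}\label{sin}
\sin\pi\xi=\pi\eta^2\prod_{n=1}^\infty\left(1+\frac{\eta^2}{n(n+1)}\right).
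\end{equation}
The function $X=\tan(\pi\tau/2)=u+iv$ maps $(H/2\Z)\cup\{i\infty\}$ onto $H$.
It sends $i\infty$ to $i$, the side $I$ to the negative axis, and the slit to
$[0,i\tanh(\pi h/2)]$. We have
$$u=\frac{\sin\pi\xi}{\cosh\pi\eta+\cos\pi\xi},\qquad
v=\frac{\sinh\pi\eta}{\cosh\pi\eta+\cos\pi\xi}.$$

{\em Upper estimate.} On $C$, the ratio
$$\frac uv=\frac{\sin\pi\xi}{\sinh\pi\eta}=\frac{\eta}{1+\eta^2}
\prod_{n=1}^\infty\frac{1+\eta^2/(n(n+1))}{1+\eta^2/(n+1)^2}$$
increases with $\eta$. So it is at most $1/\sinh(\pi/2)<\tan0.41$. Thus the
bounded harmonic function $\arg X-\pi/2$ exceeds $-0.41$ on $C$. It equals
$\pi/2$ on $I$, and it vanishes on $S$ and at $i\infty$. Hence
$\pi\omega_I/2<0.41\,\omega_C$. For $h=h^*$ we have
$\omega_C=(1-\omega^*)/2$, so
$$\omega^*<0.41/(\pi+0.41)<0.11545.$$

{\em Lower estimate.} Choose $h$ with $\tanh(\pi h/2)=\sqrt3/2$. Then
$Y=\sqrt{X^2+3/4}$ maps the slit half-plane onto $H$. It sends $i$ to $i/2$,
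and $I$ to $(-\infty,-\sqrt3/2)$. We claim that $\Rea Y>0.6$ on $C$. In view of
the identity
$$\left((\Rea Y)^2-0.36\right)\left(0.36+(\Ima Y)^2\right)
=0.27-(0.36-u^2)(0.36+v^2),$$
it is enough to prove that $(0.36-u^2)(0.36+v^2)<0.27$ at the points of $C$
where $u<0.6$.

By (\ref{sin}) and the product formula for $\sinh(\pi\eta/2)$,
$$\cosh\pi\eta-1\leq\frac{\pi^2\eta^2}{2}e^{\pi^2\eta^2/12}
\leq\frac{\pi^2\eta^2}{2}(1+\eta^2)\leq\frac\pi2\sin\pi\xi.$$
So the quantity
$$D=1+|X|^2-|1+X^2|=\frac{2(\cosh\pi\eta-1)}{\cosh\pi\eta+\cos\pi\xi}$$
satisfies $D\leq\pi u<2$. From $(1+|X|^2)^2-|1+X^2|^2=4v^2$ we get
$$v^2=\frac D2+\frac{Du^2}{2-D}\leq1.6u+\frac{u^3}{0.6-u}.$$
Therefore
$$(0.36-u^2)(0.36+v^2)\leq p(u):=0.1296+0.576u-0.36u^2-u^3+u^4.$$
The polynomial $p$ is concave on $[0,0.6]$, with $p(0.45)<0.266$ and
$p'(0.45)=0.009$. So $p<0.27$ there, and the claim follows.

Thus $Y(Q_h)$ contains the quadrant $\{Y\in H:\Rea Y<0.6\}$. At the point $i/2$
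of this quadrant, the vertical side has harmonic measure
$(2/\pi)\arctan(5/6)<0.443$. The ray $(-\infty,-\sqrt3/2)$ has harmonic measure
$$\frac1\pi\left(\frac\pi6-\arctan\frac{1}{2.4+\sqrt3}\right)=0.09108\ldots.$$
Passing to the larger region $Y(Q_h)$, we obtain $\omega_I>0.091$ and
$\omega_S>0.465$, so $\omega_C<0.444$. As $\omega_S>\omega_C$, we have $h>h^*$.
Since $\omega_I$ decreases with $h$, we conclude that $\omega^*>0.091$.
This completes the proof of (\ref{num}).
\vspace{.1in}

{\em Remark.} The image of $C$ under $Y$ is close to a vertical line. A rough
computation based on this suggests that $\delta^*\approx0.987$. This
approximation is not proved here.

\end{document}
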